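\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,a4wide}
\newcommand{\vol}{\operatorname{vol}}
\title{Bounded coordinates at the Schwarzschild singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We ask whether a change of coordinates can make the Schwarzschild metric and
its inverse bounded at $r=0$. It is shown that no continuously differentiable
transformation can do so, even if the new components are allowed to be
discontinuous there. This strengthens the known $C^0$-inextendibility across
$r=0$ to $L^\infty$-inextendibility. It is also shown that a locally
bi-Lipschitz transformation can do so, with eigenvalues arbitrarily close to
those of the Minkowski metric.
\end{abstract}

\newpage
In its usual coordinates the Schwarzschild metric of mass $m>0$ reads
\begin{equation}
g=-\left(1-\frac{2m}{r}\right)dt^2+\left(1-\frac{2m}{r}\right)^{-1}dr^2
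+r^2d\Omega^2,\qquad d\Omega^2=d\theta^2+\sin^2\theta\,d\phi^2 .
\end{equation}
The divergence at $r=2m$ disappears in Kruskal coordinates \cite{Kru}. Ho
\cite{Ho} studied a family of transformations of $(t,r)$ and proposed that some
of them remove the singularity at $r=0$ as well. Those transformations satisfy
$dr=\pm(1-2m/r)\,dt$, so their Jacobian vanishes and they only parametrize a
null hypersurface. Stoica \cite{Sto} found coordinates in which the components
$g_{\mu\nu}$ are analytic at $r=0$, but the inverse $g^{\mu\nu}$ is then
unbounded. Conversely, with $\omega\in S^2$, the coordinates
$(t,r^{3/2}\omega)\in\mathbb R^4$ make $g^{\mu\nu}$ bounded but not
$g_{\mu\nu}$.

The main negative result is Sbierski's theorem that the Kruskal spacetime has no
extension with a continuous Lorentzian metric \cite{Sbi}. It has been carried
over to other black holes \cite{Mos,Gun,MSS}. These proofs use continuity to
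obtain a chart in which the light cones are almost constant. The results for
non-smooth spaces in \cite{BHS} assume a curvature bound on the extension
instead. If the metric and its inverse are merely bounded, the cones may turn
arbitrarily fast near the boundary, and none of these arguments applies.

In this paper we settle the bounded case at $r=0$. The answer depends on which
of two classes of transformations is allowed.

\medskip\noindent
{\bf Theorem 1.} {\it Let $\iota$ be a $C^1$ embedding of the region $0<r<2m$
in a Hausdorff four-manifold. Let $V$ be a chart of that manifold such that
$g_{\mu\nu}$ and $g^{\mu\nu}$ are bounded on the part of $V$ covered by the
image of $\iota$. Then there is no sequence $x_j$ with $r(x_j)\to0$ for which
$\iota(x_j)$ converges in $V$.}

\medskip\noindent
{\bf Theorem 2.} {\it Let $\mathcal D\subset\mathbb R^4$ be the region $0<r<m$,
$0<\theta<\pi$, $0<\phi<2\pi$ in the coordinates
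$(x^1,x^2,x^3,x^4)=(r^3/3,-\cos\theta,\phi,t)$. For every $\varepsilon>0$ there
is a locally bi-Lipschitz homeomorphism $F$ of $\mathcal D$, extending
continuously by the identity to $x^1=0$, such that almost everywhere the matrix
of $F^*g$ has determinant $-1$ and eigenvalues within $\varepsilon$ of
$-1,1,1,1$.}

\medskip
Theorem 1 assumes no symmetry, no field equation and nothing about the shape of
the boundary. In particular it excludes extensions across $r=0$ in the class of
Geroch and Traschen \cite{GT}, whose metrics are locally bounded with locally
bounded inverse but need not be continuous. It also contains Sbierski's theorem
in four dimensions. Indeed, the boundary of a continuous extension is reached
by a timelike geodesic of finite length \cite{MiSu}, and in the Kruskal
spacetime $r\to0$ along such a geodesic.

\bigskip
We begin with the differentiable transformations. In terms of
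$\tau=\int_0^r(2m/r'-1)^{-1/2}dr'$ the interior metric is
\begin{equation}\label{int}
g=-d\tau^2+a^2dt^2+r^2d\Omega^2,\qquad
a\sim{\rm const}\cdot\tau^{-1/3},\quad r\sim{\rm const}\cdot\tau^{2/3}
\quad(\tau\to0).
\end{equation}
We call $\tau$ the level of a point, so that ``up'' means away from the
singularity. The norm of the spatial metric at level $\tau$ is $|\cdot|_\tau$.
We work in $\mathcal N=\{0<\tau<3\tau_0\}$, where $\tau_0$ is small and fixed.
The constants $c,C$, and those implied by $\lesssim$ and $\asymp$, depend only
on $m$.

Along a causal curve the angular displacement is at most the change of
\[
\eta(\tau)=\int_0^\tau\frac{d\tau}{r}\asymp\frac{\tau}{r}\asymp\tau^{1/3},
\]
and $|dt|\le|d\tau|/a$. Let $\ell(q,p)$ be the greatest proper time of a causal
curve joining $q$ and $p$. Since $\mathcal N$ is globally hyperbolic, $\ell$ is
continuous and is attained by a geodesic \cite{HE}.

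Suppose that Theorem 1 is false, and take a closed coordinate ball $V'\subset V$
centred at the limit point. On $\iota^{-1}(V)$ the matrix $g_{\mu\nu}$ is
continuous and has one negative eigenvalue. Let $n$ be the corresponding
eigenvector, normalized by $g(n,n)=-1$ and $d\tau(n)>0$. The Riemannian metric
\begin{equation}
h=g+2\,g(n,\cdot)\otimes g(n,\cdot)
\end{equation}
is obtained by reversing the sign of that eigenvalue, so it is uniformly
equivalent to the Euclidean metric of the chart. Using a partition of unity we
replace $n$ by a smooth upward unit timelike field on all of $\mathcal N$,
changing $h$ on $\iota^{-1}(V')$ by at most a factor $2$.

Let $d$ be the distance of $h$ on $\mathcal N$, and $B(x,R)$ its closed balls. A
short $h$-curve starting near the centre of $V'$ cannot leave $V'$. Hence small
balls there are mapped injectively into Euclidean balls of comparable radius.
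Since $\det g_{\mu\nu}$ is bounded, there are $x_0$, $R_0$ and $\Lambda$ with
\begin{equation}\label{hyp}
\tau(x_0)<R_0/4,\qquad
\vol B(x,R)\le\Lambda R^4\quad\mbox{for }x\in B(x_0,R_0),\ R\le R_0 ,
\end{equation}
where $\vol$ is the spacetime volume.

We shall show that (\ref{hyp}) is impossible for every smooth $n$. Statements
(I)--(III) below give a lower bound for the volume of balls. Statements (IV) and
(V) show that near $r=0$ one can travel through a fixed angle along a curve of
very small $h$-length. Together they put too much volume into one ball.

Two kinds of curves have controlled $h$-length whatever $n$ may be. The first
are the {\it flow lines} of $n$. They cross every level, and the $h$-length of an
arc from $q$ to $p$ equals its proper time, which is at most
$\ell(q,p)\le|\tau_p-\tau_q|$. The flow line through $x_0$ has a limit
$(t_0,\omega_0)$ as $\tau\to0$, and we may take $t_0=0$. We write $p(z,\rho)$
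for the first point $p$ above $z$ on its flow line with $\ell(z,p)=\rho$. As $n$
is uniformly timelike on compact sets, for each $\tau_1\le\tau_0$ there is
$\rho_1(\tau_1)>0$ such that
\begin{equation}\label{stop}
|t(z)|\le1,\quad \tau(z)\le\tau_1/2,\quad \rho\le\rho_1(\tau_1)
\quad\Longrightarrow\quad p(z,\rho)\mbox{ exists and has level}\le\tau_1 .
\end{equation}

The second are the curves orthogonal to $n$, which we call {\it horizontal}.
They are spacelike, and their $h$-length equals their $g$-length. A curve
$\xi(s)$ in $\mathbb R\times S^2$ has horizontal {\it lifts}
$(\sigma(s),\xi(s))$, where the level $\sigma$ solves an ordinary differential
equation. Both $|\sigma'|$ and the $h$-speed of a lift are at most
$|\xi'|_\sigma$.

We shall also rescale about sequences of points with levels $\tau_j\to0$. Choose
polar coordinates in which these points have
$\pi/4\le\theta_j\le3\pi/4$, and put
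\[
s=\tau/\tau_j,\qquad
\xi=\tau_j^{-1}\big(a_j(t-t_j),\ r_j(\theta-\theta_j),\
r_j\sin\theta_j\,(\phi-\phi_j)\big).
\]
Then $\tau_j^{-2}g$ converges locally uniformly to the Kasner metric
\begin{equation}
-ds^2+s^{-2/3}d\xi_1^2+s^{4/3}(d\xi_2^2+d\xi_3^2).
\end{equation}
Causal curves in a compact set of these coordinates subconverge to causal
curves. If their endpoints have $\ell\ge\delta\tau_j$ with $\delta>0$ fixed,
the limiting endpoints are timelike separated, by upper semicontinuity of
proper time. Recall also that the endpoints of a causal curve are timelike
separated unless the curve is an unbroken null geodesic \cite{HE}.

\medskip\noindent
(I) {\it Let continuous curves $\Gamma_j$ converge uniformly, after rescaling,
to a causal curve $(s,\xi(s))$, $s_0\le s\le s_1$, with timelike separated
endpoints. Then there are a nonempty relatively compact open set $O$ of the
Kasner spacetime and a number $C'$ such that, for large $j$,
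$d(y,\Gamma_j)\le C'\tau_j$ for all $y\in O$.}

\medskip
We argue in rescaled units. Average $\xi$ with a timelike curve having the same
endpoints, giving the latter a small weight, and smooth the result. This yields
a smooth timelike curve $(s,\zeta(s))$ with the same endpoints, as close to
$(s,\xi(s))$ as we wish. By $C^1$-small perturbations it can be made to pass
through any point $y$ of a neighbourhood $O$ of its midpoint. There is $\mu>0$,
independent of $y$ and of large $j$, such that $|\zeta'(s)|_\sigma\le1-\mu$
whenever $|\sigma-s|\le\mu$.

Starting at $\Gamma_j(s)$, lift the straight segment from its spatial position
to $\zeta(s)$. These lifts are short. They end at points $(H_j(s),\zeta(s))$,
where $H_j$ is continuous, $s_0/2<H_j<2s_1$, and $H_j(s_i)\to s_i$ for $i=0,1$.

Next lift $\zeta$ itself through $y$, in both directions. Let $\sigma_j(s)$ be
the level of this lift, continued as a constant if it reaches $s_0/2$ or
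$2s_1$. The function $s-\sigma_j(s)$ vanishes at $y$ and has derivative at least
$\mu$ wherever its modulus is at most $\mu$. Hence
$\sigma_j(s_0)\ge s_0+\mu'$ and $\sigma_j(s_1)\le s_1-\mu'$ for a fixed
$\mu'>0$. For large $j$ it follows that $H_j=\sigma_j$ at some $s$. The common
value lies strictly between $s_0/2$ and $2s_1$, so the two lifts meet there.
Their lengths are bounded, which proves (I).

\medskip
A flow line may be so nearly null that it crosses many scales before it gains a
given time separation. For such curves we need a version of (I) that is uniform
in the number of scales.

\medskip\noindent
(II) {\it There is $\varepsilon_0>0$ with the following property. Let $\Gamma$
be a causal curve from $q$ to $p$, with $8\tau_q\le\tau_p\le\tau_0$ and
$0<\rho=\ell(q,p)\le\varepsilon_0\tau_q$. Let $\lambda$ be the null geodesic
through $q$ with the same conserved momenta as a longest geodesic from $q$ to
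$p$. Then there is a set $A$ between the levels $\tau_p/4$ and $\tau_p/2$ such
that
\[
d(y,\Gamma)\lesssim\rho\quad\mbox{for all }y\in A .
\]
Each of its level sections has volume $\asymp\rho^4/\tau_p$, so that
$\vol A\asymp\rho^4$. Both $A$ and $\Gamma$ lie within spatial distance $C\rho$
of $\lambda$, level by level.}

\medskip
Choose polar coordinates $(\vartheta,\varphi)$ in which the longest geodesic
starts at $\vartheta=\pi/2$ and lies in $\varphi=0$. Let $E=a^2\dot t$ and
$L=r^2\dot\vartheta\ge0$ be its momenta with respect to upward proper time, and
put $e(\tau)^2=E^2/a^2+L^2/r^2$. Then
$\rho=\int_{\tau_q}^{\tau_p}(1+e^2)^{-1/2}d\tau$, so $e\ne0$. By (\ref{int}),
\begin{equation}\label{eratio}
(\tau/\tau')^{1/3}\lesssim e(\tau)/e(\tau')\lesssim(\tau'/\tau)^{2/3}
\qquad(\tau\le\tau').
\end{equation}
It follows that $\tau_p/(1+e_p)\lesssim\rho\lesssim\tau_p/e_p$. For small
$\varepsilon_0$ we therefore have
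\begin{equation}\label{ebound}
e_p\asymp\tau_p/\rho,\qquad
1/e(\tau)\lesssim\rho\,\tau_p^{-2/3}\tau^{-1/3}\quad(\tau\le2\tau_p),
\end{equation}
and $e\ge1$ on $[\tau_q,\tau_p]$. We define the width
$w(\tau)=(\rho\tau/e)^{1/2}$. It satisfies $w\lesssim\rho$ and
$w(\tau_p)\asymp\rho$.

Along $\lambda$ we have $dt/d\tau=E/(a^2e)$ and $d\vartheta/d\tau=L/(r^2e)$.
Introduce the coordinates
\[
X=(X^1,X^2,X^3)=(t-t_\lambda(\tau),\ \vartheta-\vartheta_\lambda(\tau),\
\varphi),
\]
and the linear function $u=-EX^1-LX^2$. Substitution in (\ref{int}) gives
\begin{equation}\label{null}
g=-\frac2e\,du\,d\tau+|dX|_\tau^2,\qquad
|dX|_\tau^2=a^2(dX^1)^2+r^2(dX^2)^2+r^2\sin^2\vartheta\,(dX^3)^2 .
\end{equation}
All points used below are within an angle $C\tau_0^{1/3}$ of $q$, so
$\sin\vartheta\asymp1$. We need three estimates in these coordinates.

The first concerns the endpoint. We have $X(q)=0$ and
\[
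X(p)=-\int_{\tau_q}^{\tau_p}\Big(\frac1e-\frac1{\sqrt{1+e^2}}\Big)
\Big(\frac E{a^2},\frac L{r^2},0\Big)d\tau .
\]
The scalar factor is $\asymp e^{-3}$. The vector has norm $e$ at level $\tau$,
and so norm $\lesssim e\,(\tau_p/\tau)^{2/3}$ at level $\tau_p$. With
(\ref{ebound}) this gives
\begin{equation}\label{end}
U:=u(p)\asymp\rho,\qquad
|X(p)|_{\tau_p}\lesssim\rho^2\tau_p^{-2/3}\tau_q^{-1/3}\le\varepsilon_0\rho .
\end{equation}

The second concerns the constant vector
$K=-e_q^{-2}(E/a_q^2,\,L/r_q^2,\,0)$, for which $du(K)=1$. For
$\tau_q/2\le\tau\le2\tau_p$ we have
$|K|_\tau\lesssim(\tau/\tau_q)^{2/3}/e_q$. By (\ref{eratio}) and
(\ref{ebound}),
\begin{equation}\label{K}
\frac{\rho^2|K|_\tau^2}{w^2}=\frac{\rho\,e\,|K|_\tau^2}{\tau}
\lesssim\frac{\rho\,\tau^{2/3}}{\tau_q^{5/3}e_q}
\lesssim\frac{\rho^2}{\tau_q^2}\le\varepsilon_0^2 .
\end{equation}

The third is that
\begin{equation}\label{width}
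0\le u\le U,\qquad |X|_\tau\lesssim w(\tau)\qquad\mbox{along }\Gamma .
\end{equation}
Indeed, by (\ref{null}) causality means $e|X'|^2\le2u'$. Thus $u$ is
nondecreasing and $\int e|X'|^2d\tau\le2U$. By (\ref{eratio}),
$\int_0^\tau d\tau/(ea^2)\lesssim\tau/(ea^2)$, so the Cauchy--Schwarz inequality
gives $a|X^1|\lesssim w$. For the angular components there are two cases. Since
$er\ge L$ at every level,
\begin{equation}\label{low}
\int_0^\tau\frac{d\tau}{er^2}\lesssim\frac{\tau}{er^2}
\qquad\mbox{if }L/r\ge|E|/a\mbox{ at level }\tau ,
\end{equation}
and then the same argument applies. Otherwise $e\asymp|E|/a$ at level $\tau$.
Since $e\ge|E|/a$ at every level, we then have
$\int_\tau^{\tau_p}d\tau/(er^2)\lesssim\tau/(er^2)$ and
$w(\tau)\gtrsim\rho(\tau/\tau_p)^{1/3}$. In this case we integrate down from
$p$. By (\ref{end}) the value at $p$ contributes at most
$C\rho(\tau/\tau_p)^{2/3}\lesssim w$. This proves (\ref{width}).

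We now move points horizontally into the two-dimensional surface
$\Sigma=\{X=uK\}$. Given $y$, let $Y$ be the constant vector $u(y)K-X(y)$, so
that $du(Y)=0$. With a large constant $b$ put
\[
T=\partial_\tau+\frac{b\rho}{\tau}K ,
\]
where $\partial_\tau$ is taken at fixed $X$. If $\varepsilon_0$ is small in terms
of $b$, then (\ref{null}) and (\ref{K}) give
\[
g(T,T)\le-bw^2/\tau^2,\qquad 2|g(T,Y)|\le\sqrt b\,w|Y|/\tau .
\]
As $T$ is timelike, there is a unique smooth function $\alpha$ for which
$Z=Y+\alpha T$ is horizontal. Writing $\beta=|\alpha|\sqrt b\,w/\tau$, we have
$0\le g(Z,Z)\le|Y|^2+\beta|Y|-\beta^2$. Hence $\beta\le2|Y|$ and
\begin{equation}\label{Z}
|Z|_h\le2|Y|,\qquad |Z(\log\tau)|\le\frac{2|Y|}{\sqrt b\,w},\qquad
|Z(u)|\le\frac{2\sqrt b\,\rho\,|Y|}{w}.
\end{equation}
The derivative of $X-uK$ along $Z$ is $Y$. Following $Z$ from $y$ for unit time
therefore leads to a point $\Pi(y)\in\Sigma$, which depends continuously on $y$.

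We apply this to the points of $\Gamma$ and of the set
\[
A=\{\tau_p/4\le\tau\le\tau_p/2,\quad U/3\le u\le2U/3,\quad
|X-uK|_{\tau_p}\le c_1\rho\},\qquad c_1\le1 .
\]
For all of them $|Y|\lesssim w$, by (\ref{K}) and (\ref{width}). First fix $b$
so large that, by (\ref{Z}), the level changes by less than a factor $1.1$ along
the way. Then $\Pi$ is defined at these points and
$d(y,\Pi(y))\lesssim\rho$. Also $\Pi(\Gamma)$ lies in a strip $|u|\le C_1\rho$,
and $\Pi(q)=q$. Next take $c_1$ and $\varepsilon_0$ so small that, by
(\ref{end}) and (\ref{Z}),
\[
u(\Pi(p))\ge3U/4,\qquad U/4\le u\le3U/4\quad\mbox{on }\Pi(A).
\]
The spatial norm of $du$ is $e$, so each level section of $A$ has volume
$\asymp\rho^2U/e_p\asymp\rho^4/\tau_p$. Moreover $|X|_\tau\lesssim\rho$ on $A$.

It remains to join $y'=\Pi(y)$, for $y\in A$, to $\Pi(\Gamma)$. Since
$\partial_\tau$ is null, the horizontal curve in $\Sigma$ through $y'$ is a graph
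$\tau=\sigma(u)$. We follow it over $|u|\le C_1\rho$, continuing $\sigma$ as a
constant if it reaches $\tau_q/2$ or $2\tau_p$. Its squared speed
$|K|^2-2\sigma'/e$ is positive, so (\ref{K}) gives
$(\log\sigma)'\le C\varepsilon_0^2/\rho$. Now
$\tau_p/5\le\tau(y')\le3\tau_p/5$. For small $\varepsilon_0$ it follows that
\[
\sigma(0)>\tau_p/8\ge\tau_q,\qquad
\sigma\big(u(\Pi(p))\big)<0.9\,\tau_p<\tau(\Pi(p)).
\]
Thus $\tau-\sigma(u)$ changes sign along $\Pi(\Gamma)$. The levels of
$\Pi(\Gamma)$ lie strictly between $\tau_q/2$ and $2\tau_p$, so $\Pi(\Gamma)$
meets the horizontal curve itself. By the Cauchy--Schwarz inequality,
(\ref{ebound}) and (\ref{K}), the squared length of that curve is at most
\[
2C_1\rho\int\Big(|K|^2-\frac{2\sigma'}{e(\sigma)}\Big)du
\lesssim\rho\Big(\rho+\int_0^{2\tau_p}\frac{d\tau}{e}\Big)\lesssim\rho^2 .
\]
This proves (II). The two statements combine as follows.

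\medskip\noindent
(III) {\it There is $Q_1$ with the following property. Let $z$ have level
$R\le1/Q_1$, and let $p(z,\varepsilon_0R)$ have level at most
$\tau_1\le\tau_0$. Then $B(z,Q_1R)$ contains a set of volume at least $R^4/Q_1$
lying within an angle $Q_1\tau_1^{1/3}$ of $z$.}

\medskip
If $p(z,\varepsilon_0R)$ has level at least $8R$, apply (II) to the flow line,
whose $h$-length is at most $\varepsilon_0R$. In the remaining case, suppose
there were counterexamples $z_j$ with $Q_1=j\to\infty$. After rescaling, their
flow lines between the levels $R_j$ and $8R_j$ subconverge to a causal curve
with timelike separated endpoints. The set $O$ given by (I) then contradicts
the choice of $z_j$.

\medskip
So far the volume bound (\ref{hyp}) has not been used. It implies that the flow
lines near a point cannot all be nearly null and nearly tangent to the spheres.

\medskip\noindent
(IV) {\it There are $J\ge8$ and $\delta_0,\tau_2>0$ with the following
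property. Let $x\in B(x_0,R_0)$, $|t(x)|\le1$, $\tau(x)\le\tau_2$, and
$\rho=\delta\tau(x)$ with $0<\delta\le\delta_0$. Starting at $x$, lift all great
circle arcs of angle at most $\rho/r(x)$, with $t$ fixed. Then some endpoint $z$
satisfies one of the following:

{\rm(a)} $p(z,\rho)$ has level less than $J\tau_z$;

{\rm(b)} between the levels $\tau_z$ and $2\tau_z$ the flow line of $z$ has
$a_z|\Delta t|\ge c\,\tau_z/J$.}

\medskip
The lifts have length $\lesssim\rho$ and change the level by at most $C\rho$.
Suppose that no endpoint satisfies (a) or (b). For small $\delta_0$ and
$\tau_2$, (\ref{stop}) shows that (II) applies to the flow line from each
endpoint $z$ to $p=p(z,\rho)$. We obtain a set $A(z)\subset B(x,C\rho)$ and a
null geodesic $\lambda$, whose angular track lies on a great circle $G(z)$.

We claim that $L/r\ge|E|/a$ at the level $\tau_J=J\tau_z$. Otherwise, since
$a/r\asymp1/\tau$, we would have $|E|/(ae)\gtrsim1/J$ at level $\tau_z$. Then
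$\lambda$ has $a_z|\Delta t|\gtrsim\tau_z/J$ between $\tau_z$ and $2\tau_z$. The
flow line is within $C\rho$ of $\lambda$, so (b) would hold, provided $\delta_0$
is small in terms of $J$.

We may therefore use (\ref{low}) below $\tau_J$, together with (\ref{ebound})
at and above it. The angle swept by $\lambda$ up to level $\tau_p$ satisfies
\begin{equation}\label{Theta}
\Theta=L\int_{\tau_z}^{\tau_p}\frac{d\tau}{er^2}
\lesssim\frac{L\rho}{r_p\,r(\tau_J)} .
\end{equation}

Fix an integer $k$ and put $D=c\rho/(k\,r(x))$. If $c$ is small, the
$D$-neighbourhoods of $k$ great circles cannot cover a disc of angular radius
$\rho/r(x)$. We can thus choose endpoints $z_1,\dots,z_k$ successively so that
$z_i$ is at an angle at least $D$ from $G(z_{i'})$ for every $i'<i$.

Consider such a pair, and let $\lambda,p,L,\Theta$ refer to $z_i$. If $A(z_i)$
meets $A(z_{i'})$ at level $\tau$, then $\lambda(\tau)$ is within an angle
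$C\rho/r_p$ of $G(z_{i'})$. Along $G(z_i)$ the sine of the signed distance to
$G(z_{i'})$ has the form $\sin\vartheta\,(\kappa_0+\kappa_1\cot\vartheta)$, with
$|\kappa_0|\ge\sin D$. The bracket is affine in $\cot\vartheta$. Hence the set of
$\vartheta\in[\pi/2,\pi/2+\Theta]$ where its modulus is at most $C\rho/r_p$ has
measure $\lesssim\Theta\rho/(r_pD)$. On the levels of $A(z_i)$ we have
$d\vartheta/d\tau\asymp L\rho/(r_p^2\tau_p)$. By (\ref{Theta}), the levels at
which the two sets meet therefore have measure
\[
\lesssim\frac{\Theta r_p\tau_p}{LD}\lesssim\frac{\rho\,\tau_p}{r(\tau_J)D}
\lesssim kJ^{-2/3}\tau_p .
\]
So the two sets overlap in a volume $\lesssim kJ^{-2/3}\rho^4$, and
\[
\vol B(x,C\rho)\ge\vol\bigcup_iA(z_i)\ge(ck-Ck^3J^{-2/3})\rho^4 .
\]
Taking first $k$ and then $J$ large contradicts (\ref{hyp}). This proves (IV).

\medskip
From now on we use polar coordinates $(\theta,\phi)$ in which $\omega_0$ lies on
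the equator. The next statement provides one step of a path around the sphere.

\medskip\noindent
(V) {\it There is $Q$ with the following property. Let $x\in B(x_0,R_0/2)$ have
$|t|\le1$, $\pi/4\le\theta\le3\pi/4$ and level $\tau\le Q^{-2}$. Then there is a
point $x'$ of the same level, at spatial distance at most $Q\tau$ from $x$,
with}
\[
d(x,x')\le Q\tau,\qquad \theta(x')\ge\theta(x)+\frac{\tau}{Qr}.
\]

Suppose that $x_j$ is a counterexample for $Q=j$, and rescale about $x_j$. We
pass to subsequences when necessary. Move from $x_j$ towards increasing
$\theta$ through a spatial distance $\tau_j/j$, keeping $\tau,t,\phi$ fixed. The
end of this arc must have $d$-distance more than $j\tau_j$ from $x_j$. The arc
therefore contains points at the $d$-distances $3i\sqrt j\,\tau_j$ from $x_j$,
for all integers $0\le i\le\sqrt j/6$. The balls of radius $\sqrt j\,\tau_j$
about these points are disjoint.

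Exhaust the Kasner spacetime by compact sets $\Omega_j$, so slowly that they lie
in the rescaled charts and have rescaled volume at most $j^{1/4}$. One of the
balls, with centre $y_j$ say, meets $\Omega_j$ in a rescaled volume tending to
zero. The points $y_j$ tend to $o=(1,0)$ in rescaled coordinates, and lie in
$B(x_0,R_0)$ because $j\tau_j\le1/j$. By (I) we conclude:

\medskip
$(*)$ {\it If curves lying within $d$-distance $O(\tau_j)$ of $y_j$ converge to a
causal curve, its endpoints are not timelike separated. In particular it is an
unbroken null geodesic.}

\medskip
Apply (IV) at $y_j$. For fixed $\delta$, alternative (a) can hold for only
finitely many $j$. Otherwise the flow lines between the levels $\tau_z$ and
$J\tau_z$ would violate $(*)$. Letting $\delta=\delta_j$ tend to zero slowly, we
obtain points $z_j$ satisfying (b), joined to $y_j$ by lifts that shrink to $o$.
By $(*)$, their flow lines converge on $1/2\le s\le2$ to a null geodesic
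$\gamma_1$ through $o$. By (b), its conserved momentum in the direction $\xi_1$
is not zero.

Next lift the meridian through $y_j$ towards increasing $\theta$, with $t$
fixed. Stop when the level reaches $\tau_j/2$ or $2\tau_j$, or when $\theta$ has
increased by $2\eta(2\tau_j)$. Along this lift $|d\eta|\le d\theta$. Let
$\Delta\theta$ and $\Delta\eta$ be the total changes. From its end, return to the
level $\tau_j$ along a flow line, arriving at $x_j'$. The return decreases
$\theta$ by at most $|\Delta\eta|$.

The spatial distance from $x_j$ to $x_j'$ is $O(\tau_j)$, and
$d(x_j,x_j')\le j\tau_j/2+C\tau_j$. Since $x_j$ is a counterexample, for large
$j$ we must have
\[
0\le\Delta\theta-|\Delta\eta|<\frac{\tau_j}{j\,r_j}.
\]
This excludes the third way of stopping, because
$\eta(2\tau_j)\asymp\tau_j/r_j$. It also forces the lifts to converge to a null
segment $\gamma_2$, running from $o$ to the level $s=1/2$ or $s=2$, on which
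$\xi_1=\xi_3=0$.

Join $\gamma_2$ to the half of $\gamma_1$ on the other side of the level $s=1$.
The result is a causal curve with a corner at $o$, and it is a limit of curves
within $d$-distance $O(\tau_j)$ of $y_j$. This contradicts $(*)$ and proves (V).

\medskip
We can now finish the proof of Theorem 1. Start on the flow line of $x_0$ at a
very small level $\tau$, and apply (V) repeatedly until $\theta\ge2$. At most
$Qr/\tau$ steps are needed. Their total $d$-length is at most $Q^2r$, the total
change of $t$ is at most $Q^2r/a$, and each step changes $\theta$ by at most
$Q\tau/r$. All three quantities tend to zero with $\tau$. In particular the
hypotheses of (V) hold at every step.

Given an integer $k$, choose $\tau_1\le\tau_0$ with
$Q_1\tau_1^{1/3}+\eta(\tau_1)<1/(10k)$. Then choose $R$ so small that
\[
R\le\tau_1/2,\qquad R\le1/Q_1,\qquad \varepsilon_0R\le\rho_1(\tau_1),\qquad
(Q_1+2)R\le R_0 .
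\]
For small enough $\tau<R$, the steps provide $k$ points of $B(x_0,R_0/2)$ with
mutual angles at least $1/(4k)$ and mutual $d$-distances at most $R$. Move each
of them up its flow line to the level $R$. This takes length at most $R$,
changes the angle by at most $\eta(\tau_1)$, and keeps $|t|\le1$.

By (\ref{stop}) and (III) we obtain $k$ sets, each of volume at least
$R^4/Q_1$. Their angular projections are disjoint, and they all lie in the ball
of radius $(Q_1+2)R$ about the first of the $k$ points. Thus (\ref{hyp}) gives
\begin{equation}
k\le\Lambda\,Q_1(Q_1+2)^4 .
\end{equation}
Since $k$ was arbitrary, this is a contradiction, and Theorem 1 is proved.

\bigskip
We turn to the Lipschitz transformations. The coordinates of Theorem 2 are of
the type first used by Schwarzschild \cite{Sch}, and in them
$\det g_{\mu\nu}=-1$. We use two published results, stated for a cube
$\mathcal C\subset\mathbb R^4$.

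The first is due to M\"uller and \v Sver\'ak \cite{MuSv}. Let $\mathcal U$ be a
bounded, relatively open subset of $SL(4,\mathbb R)$ whose rank-one convex hull
contains the identity. Then there is a Lipschitz map $F$ on $\mathcal C$, equal
to the identity on $\partial\mathcal C$, with $DF\in\mathcal U$ almost
everywhere. The hull contains every matrix obtained from $\mathcal U$ by
repeatedly averaging two matrices whose difference has rank at most one.

The second is due to Ball \cite{Ball}. A Lipschitz map that is the identity on
$\partial\mathcal C$ and has $\det DF=1$ almost everywhere is a homeomorphism of
$\mathcal C$, and its inverse has weak derivative $(DF)^{-1}\circ F^{-1}$. Such
a map is therefore bi-Lipschitz.

Let $G$ be a symmetric matrix of determinant $-1$ with eigenvalues
$-\mu_0,\mu_1,\mu_2,\mu_3$, all $\mu_i>0$, and orthonormal eigenvectors
$v_0,\dots,v_3$. Consider the two pairs of shears
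\begin{equation}
S_\pm=I\pm\nu\,v_1v_0^{T}\qquad\mbox{and}\qquad S_\pm=I\pm\nu\,v_0v_1^{T}.
\end{equation}
Passing from $G$ to $S_\pm^TGS_\pm$ changes only the block belonging to
$v_0,v_1$, and preserves its determinant. The first pair raises its trace by
$\nu^2\mu_1$, and the second lowers it by $\nu^2\mu_0$. We can therefore choose a
pair for which the trace becomes $1-\mu_0\mu_1$. The block then has eigenvalues
$1$ and $-\mu_0\mu_1$. Moreover $S_+$ and $S_-$ have average $I$, and their
difference has rank at most one.

Repeat this for each of the two new matrices with $\mu_2$, and then for each of
the four resulting matrices with $\mu_3$. Multiplying the successive shears
gives eight matrices $P\in SL(4,\mathbb R)$ such that
\begin{equation}
P^TGP\ \mbox{ has eigenvalues }-1,1,1,1 .
\end{equation}
Three rounds of rank-one averaging lead from these matrices back to $I$. Their
norms are bounded when $G$ ranges over a compact set.

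Divide $\mathcal D$ into a locally finite family of closed cubes with disjoint
interiors, each of diameter less than its distance from $x^1=0$. In each cube
take for $G$ the metric at the centre, and for $\mathcal U$ a neighbourhood of
the eight matrices. If the cubes and the neighbourhoods are small enough, then
$P^Tg(y)P$ has eigenvalues within $\varepsilon$ of $-1,1,1,1$ for all
$P\in\mathcal U$ and all $y$ in the cube.

The two quoted results give a bi-Lipschitz map of each cube onto itself that
fixes its boundary. These maps fit together to a locally bi-Lipschitz
homeomorphism $F$ of $\mathcal D$, with $|F(x)-x|\le x^1$. The matrix
\begin{equation}
F^*g=DF^T\,(g\circ F)\,DF
\end{equation}
has the required determinant and eigenvalues almost everywhere. This proves
Theorem 2.

\medskip
Continuing $F^*g$ to $x^1\le0$ by the Minkowski matrix gives a bounded metric
with bounded inverse, in which $r=0$ is the coordinate hyperplane $x^1=0$. In
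this sense the singularity can be removed by an invertible transformation, as
was hoped in \cite{Ho}. The eigenvector $n$ then jumps from point to point, and
the flow lines and lifts used above are no longer available. Theorem 1 shows
that these jumps cannot be smoothed without losing the bounds. We make no claim
that the continued metric satisfies the field equations, and we have not
considered bounded extensions through infinity. Finally, the proof of Theorem 1
used only the form (\ref{int}), so it applies equally to the singularity of the
Schwarzschild--(anti-)de Sitter metrics of positive mass.

\section*{Acknowledgements}
Several tools used here are borrowed. The Riemannian metric attached to a
timelike field is classical \cite{HE}, and was used for quantitative estimates
by Chen and LeFloch \cite{CL}. The coordinates (\ref{null}) are of the kind that
underlies Penrose's plane wave limit \cite{Pen}. A comparison of volume with the
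fourth power of time separation was used by Le \cite{Le} as an obstruction to
more regular extensions.

\end{document}
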